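\documentclass[12pt, a4paper]{article}
\usepackage[a4paper,top=2cm,bottom=2cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\HH}{\mathbb H}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tJ}{\widetilde{\mathcal J}}
\newcommand{\ttau}{\widetilde\tau}
\newcommand{\talpha}{\widetilde\alpha}
\newcommand{\fpt}{\mathrm{fpt}}
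\newcommand{\tfpt}{\widetilde{\mathrm{fpt}}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ini}{\mathrm{in}}
\title{Higher test ideals and the minimal exponent\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We attach to a hypersurface in a smooth variety of characteristic $p$ a family of ideals indexed by real numbers $\alpha\geq0$, equal to the test ideals for $\alpha<1$. We prove that for large $p$ they are the reductions of the ideals defined by Saito's microlocal $V$-filtration, up to a shift of $\alpha$ by at most $c/p$, with $c$ independent of $\alpha$ and $p$. This extends the theorem of Hara and Yoshida \cite{HY} to higher multiplier ideals. As consequences, the minimal exponent of any complex hypersurface singularity is a limit of thresholds defined in characteristic $p$, and the Steenbrink spectrum can be read off from one general reduction.
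\end{abstract}

\section{Introduction}
Let $X$ be a smooth complex variety of dimension $n$, let $f$ be a nonzero regular function on $X$, and let $x$ be a zero of $f$. Write $f_\kappa$ for a reduction of $f$ to a finite field $\kappa$ of characteristic $p$. Hara and Yoshida \cite{HY} proved that, for fixed $\alpha$ and a general reduction, the multiplier ideal $\mathcal J(f^\alpha)$ reduces to the test ideal $\tau(f_\kappa^\alpha)$. It follows that the log canonical threshold is the limit of the $F$-pure thresholds $\fpt_x(f_\kappa)$, see \cite{MTW}.

Both families of ideals are determined by their members with $\alpha<1$. In characteristic zero, Hodge theory continues the family in a nontrivial way. Saito's microlocal $V$-filtration \cite{Sa94,Sa16} gives ideals $\tJ(f^\alpha)$, $\alpha\geq0$, which equal $\mathcal J(f^\alpha)$ for $\alpha<1$. Up to indexing, these are the higher multiplier ideals of Schnell and Yang \cite{SY}, and they agree modulo $f$ with the Hodge ideals of Musta\c t\u a and Popa \cite{MP1}. Their first jump at $x$ is the minimal exponent $\talpha_x(f)$, the negative of the largest root of the reduced local Bernstein--Sato polynomial. For an isolated singularity they also determine the Steenbrink spectrum.

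Several parts of this picture have been related to characteristic $p$. Musta\c t\u a, Takagi and Watanabe \cite{MTW} obtained roots of the Bernstein--Sato polynomial from their $\nu$-invariants, and observed that this method misses the root $-n/2$ of a quadric. Musta\c t\u a \cite{Mu} described test ideals through differential operators acting on the graph embedding. Dodd \cite{Do} studied Hodge and conjugate filtrations on $\cD$-modules. Kawakami and Witaszek \cite{KW} introduced higher $F$-injective singularities, a counterpart of the higher Du Bois conditions, which for hypersurfaces say that $\talpha_x(f)\geq k+1$ for an integer $k$. To our knowledge, the following question has remained open.

\begin{question}\label{question}
Are there ideals, defined intrinsically in characteristic $p$, which are related to $\tJ(f^\alpha)$ as test ideals are related to multiplier ideals? In particular, does the $F$-pure threshold extend to an invariant whose limit, as $p\to\infty$, is the minimal exponent?
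\end{question}

\subsection{The answer}
We answer both parts affirmatively, with no assumption on the singularities of $f$ and no ordinarity hypothesis.

Let $R$ be a smooth domain over a perfect field of characteristic $p$, let $0\neq f\in R$, and let $\cD$ be the ring of differential operators without divided powers. For $\alpha\geq0$ put
\begin{equation}\label{digits}
k=\lfloor\alpha\rfloor,\qquad j=\lfloor p\alpha\rfloor,\qquad \gamma=p\alpha-j.
\end{equation}
The elements $g\in R$ which satisfy the functional equation
\begin{equation}\label{functional}
(s-j)^k\,g\,f^{s-j}\ \in\ \cD[s]\cdot\tau(f^\gamma)f^s+(s-j)^{k+1}R_f[s]f^s
\end{equation}
form the Frobenius power $I^{[p]}$ of a unique ideal $I$. We call $I$ the \emph{higher test ideal} and denote it by $\ttau(f^\alpha)$. The \emph{$F$-minimal exponent} of $f$ at a zero $x$ is
\[
\tfpt_x(f):=\inf\{\alpha\geq 0:\ \ttau(f^\alpha)_x\neq R_x\}.
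\]
In \S3 we show that these ideals decrease with $\alpha$, have rational and discrete jumps, and equal $\tau(f^\alpha)$ for $\alpha<1$. In particular $\fpt_x(f)=\min\{1,\tfpt_x(f)\}$.

We return to a complex function $f$. The meaning of a general reduction, and the simultaneous reduction of all the ideals $\tJ(f^\alpha)$, are explained in \S2.1 and \S4.2.

\begin{theorem}\label{main}
There is a constant $c$ such that, for a general reduction $f_\kappa$ and all real $\alpha\geq0$,
\[
\tJ(f^{\alpha+c/p})_\kappa\ \subset\ \ttau(f_\kappa^\alpha)\ \subset\ \tJ(f^\alpha)_\kappa .
\]
In particular, for each fixed $\alpha$ we have $\ttau(f_\kappa^\alpha)=\tJ(f^\alpha)_\kappa$ for a general reduction.
\end{theorem}

\subsection{Further consequences}

\subsubsection{The minimal exponent}
The second part of Question \ref{question} is answered with a rate of convergence.

\begin{corollary}\label{minexp}
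Let $x$ be a singular point of the hypersurface $(f=0)$. For a general reduction,
\[
\talpha_x(f)-\frac cp\ \leq\ \tfpt_x(f_\kappa)\ \leq\ \talpha_x(f).
\]
Hence $\talpha_x(f)=\lim_{p\to\infty}\tfpt_x(f_\kappa)$.
\end{corollary}

\subsubsection{Roots of the Bernstein--Sato polynomial}
Let $\widetilde b_f(s)=b_f(s)/(s+1)$ be the reduced Bernstein--Sato polynomial. In characteristic $p$, set
\[
\widetilde\nu_x(f_\kappa):=\sup\{j\in\mathbb N:\ \ttau(f_\kappa^{j/p})\text{ is trivial at }x\}.
\]
This continues the invariant $\nu_f(p)$ of \cite{MTW} beyond the value $p-1$.

\begin{theorem}\label{roots}
For a general reduction, every integer $j\geq 0$ with $\ttau(f_\kappa^{j/p})\neq\ttau(f_\kappa^{(j+1)/p})$ has the form $j=p\alpha-\rho$, where $\alpha$ is a jumping number of the family $\tJ(f^\bullet)$ and $\widetilde b_f(-\rho)=0$. If $x$ is a singular point of $(f=0)$, then for a general reduction
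\[
\widetilde\nu_x(f_\kappa)=p\,\talpha_x(f)-\rho_\kappa\quad\text{with}\quad\widetilde b_f(-\rho_\kappa)=0.
\]
\end{theorem}

For a nondegenerate quadric one finds $\widetilde\nu_0=pn/2-n/2$, so the root $-n/2$ does appear (Example \ref{diagonal}).

\subsubsection{The spectrum and higher rational singularities}

\begin{corollary}\label{spectrum}
$(1)$ Suppose that $x$ is an isolated critical point of $f$, with spectral numbers $\alpha_1,\dots,\alpha_\mu\in(0,n)$, and fix $\alpha\geq0$. For a general reduction, with Jacobian ideal $\mathrm{Jac}(f_\kappa)$,
\[
\#\{i:\alpha_i\leq\alpha\}=\mathrm{length}\ \cO_{X_\kappa,x}\big/\big(\ttau(f_\kappa^\alpha)+\mathrm{Jac}(f_\kappa)\big).
\]
$(2)$ Suppose that $(f=0)$ is reduced. It has $k$-rational singularities if and only if $\ttau(f_\kappa^{k+1})$ is the unit ideal for a general reduction.
\end{corollary}

\subsection{Organization}
Notation and the results we quote are collected in \S2. In \S3 we construct the higher test ideals and prove their basic properties, which hold for every $p$. Theorem \ref{main} is proved in \S4. There a Higgs complex on a log resolution computes $\tJ$, a twisted de Rham complex approximates the module $\cD[s]f^s$, and the Cartier isomorphism relates the two. The consequences and an example are given in \S5.

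\section{Preliminaries}

\subsection{Convention}
All our statements are local, so we assume that $X=\mathrm{Spec}\,R$ is integral and has \'etale coordinates $x_1,\dots,x_n$. We write $\partial_i=\partial/\partial x_i$, $f_i=\partial_if$, $dx=dx_1\wedge\dots\wedge dx_n$ and $U=\mathrm{Spec}\,R_f$. Over any base ring, $\cD=\bigoplus_{b\in\mathbb N^n}R\,\partial^b$ is the ring in which the $\partial_i$ commute and $[\partial_i,r]=\partial_i(r)$. It is the enveloping algebra of the derivations of $R$, so it does not depend on the coordinates. In characteristic $p$ the elements $\partial_i^p$ are nonzero in $\cD$, although they act on $R$ by zero.

Given finitely many objects of finite type over $\mathbb C$, we choose models over a finitely generated subring $A\subset\mathbb C$. A \emph{reduction} is the fiber over a closed point of $\mathrm{Spec}\,A$, with residue field $\kappa$ of characteristic $p$. A statement holds for a \emph{general reduction} if it holds at all closed points after inverting one nonzero element of $A$. In particular we may assume that $p$ exceeds any given bound.

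\subsection{Test ideals}
Let $R$ be smooth over a perfect field of characteristic $p$. It is free over $R^p$ on the monomials $x^b$ with $0\leq b_i<p$. The Cartier operator on top forms defines $\Phi:R\to R$ by $\mathrm C(g\,dx)=\Phi(g)\,dx$. The image of $\cD$ in $\mathrm{End}(R)$ is $\mathrm{End}_{R^p}(R)$. Therefore $\cD\cdot I=\Phi(I)^{[p]}$ for any ideal $I$, and the ideals stable under all $\partial_i$ are exactly the Frobenius powers. By faithful flatness, $I^{[p]}\subset J^{[p]}$ implies $I\subset J$.

The ideals $\Phi^e(f^{\lceil p^e\alpha\rceil}R)$ increase with $e$, and their stable value is $\tau(f^\alpha)$. Thus
\begin{equation}\label{testrules}
\tau(f^{\alpha+1})=f\,\tau(f^\alpha),\qquad \tau(f^{\alpha})=\Phi(\tau(f^{p\alpha})).
\end{equation}
The family $\tau(f^\alpha)$ is decreasing and right continuous, and its jumps are rational and discrete \cite{BMS}. If $H$ is a smooth hypersurface with $f|_H\neq0$, then $\tau((f|_H)^\alpha)\subset\tau(f^\alpha)\cO_H$ \cite{HY}.

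\subsection{The module generated by $f^s$}
Over any base ring, $R_f[s]f^s$ is a $\cD[s]$-module by $\partial_i(gf^s)=(\partial_ig+sgf_i/f)f^s$. Put $[s]_i=s(s-1)\cdots(s-i+1)$. We embed the polynomial ring $R[\lambda]$ in this module $R$-linearly by
\[
\lambda^i\longmapsto[s]_i\,f^{s-i}.
\]
The image is a $\cD[s]$-submodule, on which $\partial_i$ and $s$ act by
\begin{equation}\label{operators}
\nabla_i=\partial_i+\lambda f_i,\qquad s=\lambda\partial_\lambda+\lambda f.
\end{equation}
Multiplication by $\lambda$ commutes with $\cD$ and satisfies $s\lambda=\lambda(s+1)$.

\subsection{Higher multiplier ideals}
Over $\mathbb C$, the module $R[\lambda]$ is the direct image $B_f$ of $\cO_X$ under the graph embedding, with $\partial_t=-\lambda$ and $s=-\partial_tt$. Let $F_kB_f$ consist of the polynomials of degree at most $k$. Let $V^\bullet B_f$ be the Kashiwara--Malgrange filtration, indexed so that $s+\beta$ is nilpotent on $\gr_V^\beta$. For $\alpha=k+\beta$ with $k\in\mathbb N$ and $0\leq\beta<1$, define $\tJ(f^\alpha)$ by
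\[
\gr^F_kV^{>\beta}B_f=\tJ(f^\alpha)\,\lambda^k .
\]
In the notation of \cite{Sa16} this is $\widetilde V^{>\alpha}\cO_X$. These ideals decrease with $\alpha$, and equal $\mathcal J(f^\alpha)$ for $\alpha<1$ by \cite{BS}. By \cite{Sa94,Sa16} (see also \cite{MP1}),
\begin{equation}\label{saitomin}
\tJ(f^\alpha)_x=R_x\iff\alpha<\talpha_x(f).
\end{equation}

Fix a projective log resolution $\pi:Y\to X$ of $f$ which is an isomorphism over $U$. Put $g=f\circ\pi$, $\Delta=\mathrm{div}(g)$, $E=\Delta_{\mathrm{red}}$ and
\[
G_\beta=E+\lfloor\beta\Delta\rfloor\qquad(\beta\geq0).
\]
We use two results of Saito. In both, $0\leq\beta<1$.
\begin{itemize}
\item[(V1)] As a module over $\gr\,\cD_Y[s]$, where $s$ has order one, $\gr^FV^{>\beta}B_g$ is generated by its degree zero part $\cO_Y(-\lfloor\beta\Delta\rfloor)$ \cite[Proposition 3.5]{Sa90}.
\item[(V2)] For the associated filtered right $\cD$-modules, the trace map is a filtered quasi-isomorphism $\pi_+(V^{>\beta}B_g,F)\to(V^{>\beta}B_f,F)$.
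\end{itemize}
Statement (V2) is the bifiltered strictness of the direct image \cite[3.3.17 and 5.3.1]{Sa88}. Indeed, all summands of $\pi_+\cO_Y$ other than $\cO_X$ are supported on $(f=0)$, and $V^{>0}$ vanishes on their graph embeddings.

\subsection{The Cartier isomorphism}
Let $Y$ be smooth over a perfect field of characteristic $p$, let $E$ be a simple normal crossing divisor, and let $G$ be a divisor supported on $E$. The inverse Cartier operator sends $h$ to $h^p$, $dh$ to $h^{p-1}dh$ and $d\log h$ to $d\log h$. It is compatible with wedge products and gives isomorphisms
\begin{equation}\label{cartier}
\mathrm C^{-1}:\Omega^q_Y(\log E)(-\lceil G/p\rceil)\xrightarrow{\ \sim\ }\mathcal H^q\big(\Omega_Y^\bullet(\log E)(-G),d\big),
\end{equation}
see \cite[Lemma 3.3]{Ha}.

\section{Higher test ideals}
In this section $R$ is smooth over a perfect field of arbitrary characteristic $p>0$, and $0\neq f\in R$.

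\subsection{Construction}
For a $\cD[s]$-submodule $M\subset R_f[s]f^s$ and integers $a$ and $k\geq0$, put
\[
L_{a,k}(M)=\{h\in R_f:\ (s-a)^khf^{s-a}\in M+(s-a)^{k+1}R_f[s]f^s\}.
\]
If $M\subset R[\lambda]$, we also consider its coefficients of \emph{lowest} order,
\[
\ini_j(M)=\{g\in R:\ g\lambda^j\in M+\lambda^{j+1}R[\lambda]\}.
\]

\begin{lemma}\label{twodefs}
Let $M\subset R[\lambda]$ be a $\cD[s]$-submodule and let $j=pk+a$ with $0\leq a<p$. Then $\ini_j(M)=f^{pk}L_{a,k}(M)$, and this ideal is a Frobenius power.
\end{lemma}
\begin{proof}
The polynomial $[s]_j$ vanishes to order exactly $k$ at $s=a$, and $[s]_i$ vanishes there to order greater than $k$ when $i>j$. Hence, for a constant $u\in\mathbb F_p^\times$,
\begin{equation}\label{leading}
g\lambda^j+(\text{higher terms})\equiv u\,(s-a)^k\,gf^{-pk}f^{s-a}\pmod{(s-a)^{k+1}}.
\end{equation}
This proves one inclusion. Conversely, let $w\in M$ be congruent to $(s-a)^khf^{s-a}$ modulo $(s-a)^{k+1}$. Then
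\[
w'=\prod_{b\in\mathbb F_p,\ b\neq a}(s-b)^{k+1}\cdot w\in M
\]
is divisible by $[s]_j$, so it lies in $\lambda^jR_f[\lambda]\cap R[\lambda]=\lambda^jR[\lambda]$. By \eqref{leading}, its coefficient of $\lambda^j$ is a nonzero constant times $f^{pk}h$.

By \eqref{operators}, $\nabla_i$ acts on lowest coefficients as $\partial_i$. So the ideal $\ini_j(M)$ is stable under all $\partial_i$, and is a Frobenius power.
\end{proof}

\begin{definition}
For $0\leq\gamma<1$ put $N_\gamma=\cD[s]\cdot\tau(f^\gamma)f^s\subset R[\lambda]$. With $j$ and $\gamma$ as in \eqref{digits}, define $\ttau(f^\alpha)$ by
\[
\ttau(f^\alpha)^{[p]}=\ini_j(N_\gamma).
\]
\end{definition}

By Lemma \ref{twodefs}, this agrees with \eqref{functional}. The construction commutes with localization. It depends only on the ideal $(f)$, because conjugation by $u^s$ is an automorphism of $\cD[s]$ for any unit $u$. Thus it makes sense for an effective divisor on any smooth variety.

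\begin{lemma}\label{shift}
Put $N'=\cD[s]\cdot(f,f_1,\dots,f_n)f^s$. Then $N_0=R\oplus\lambda N'$, and $N'\subset N_\gamma$ for all $0\leq\gamma<1$.
\end{lemma}
\begin{proof}
Every element of $\cD[s]$ can be written as $r+\sum_iP_i\partial_i+Qs$ with $r\in R$. In $R[\lambda]$ we have $\nabla_i(1)=\lambda f_i$ and $s(1)=\lambda f$. Since $\cD[s]\lambda=\lambda\cD[s]$, the first assertion follows.

For the second, take $q=p^e$ with $\lceil q\gamma\rceil\leq q-1$. Then
\[
\mathrm C^e\Big(f^{q-1}df\wedge\bigwedge_{l\neq i}x_l^{q-1}dx_l\Big)=df\wedge\bigwedge_{l\neq i}dx_l=\pm f_i\,dx,
\]
so $f_i\in\tau(f^\gamma)$. Also $f\in\tau(f^1)\subset\tau(f^\gamma)$.
\end{proof}

\subsection{Basic properties}

\begin{proposition}\label{basic}
The higher test ideals have the following properties.
\begin{itemize}
\item[$(1)$] $\ttau(f^\alpha)=\tau(f^\alpha)$ for $\alpha<1$.
\item[$(2)$] The family $\ttau(f^\alpha)$ is decreasing and right continuous, and its jumps are rational and discrete.
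\item[$(3)$] $(f,f_1,\dots,f_n)\,\ttau(f^\alpha)\subset\ttau(f^{\alpha+1})$.
\end{itemize}
\end{proposition}
\begin{proof}
(1) Here $k=0$, and setting $s=j$ gives $L_{j,0}(N_\gamma)=\cD\cdot f^j\tau(f^\gamma)$. By \eqref{testrules} this equals $\cD\cdot\tau(f^{p\alpha})=\tau(f^\alpha)^{[p]}$.

(2) For fixed $j$, the ideal $\ini_j(N_\gamma)$ depends only on $\tau(f^\gamma)$ and decreases with $\gamma$. By Lemma \ref{shift}, $\ini_{j+1}(N_0)=\ini_j(N')\subset\ini_j(N_\gamma)$. So the family is decreasing. The other assertions follow from the same ones for test ideals.

(3) Jacobson's formula gives $\nabla_i^p=\lambda^pf_i^p$ on $R[\lambda]$. The identity $(s^p-s)[s]_i=[s]_{i+p}$ gives $s^p-s=\lambda^pf^p$. Hence $f_i^p$ and $f^p$ multiply $\ini_j(N_\gamma)$ into $\ini_{j+p}(N_\gamma)$.
\end{proof}

The next statements are the analogues of known properties of the minimal exponent \cite{MP1}. They are not needed for Theorem \ref{main}.

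\begin{proposition}
Let $x$ be a closed point at which $f$ has multiplicity $d\geq1$.
\begin{itemize}
\item[$(1)$] If $d=1$, then $\tfpt_x(f)=\infty$. If $d\geq2$, then $\tfpt_x(f)$ is a rational number at most $n/d$.
\item[$(2)$] If $H$ is a smooth hypersurface through $x$ and $f|_H\neq0$, then $\tfpt_x(f|_H)\leq\tfpt_x(f)$.
\end{itemize}
\end{proposition}
\begin{proof}
Choose coordinates that generate the maximal ideal at $x$.

(1) The case $d=1$ follows from Proposition \ref{basic}. Let $d\geq2$. The module $N_\gamma$ is additively generated by the elements $\nabla^bs^l(g)$ with $g\in\tau(f^\gamma)$. If some $b_i\geq p$, such an element is divisible by $f_i^p$, so it vanishes at $x$. Otherwise, by \eqref{operators}, its coefficient of $\lambda^j$ has order at least $\mathrm{ord}_x(g)+jd-n(p-1)$. For $q=p^e\gg0$ we have $g\in\Phi^e(f^{\lceil q\gamma\rceil}R)$, so
\[
\mathrm{ord}_x(g)\geq\frac{q\gamma d-n(q-1)}q>\gamma d-n .
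\]
The coefficient therefore has order greater than $p(\alpha d-n)$. It vanishes at $x$ when $\alpha\geq n/d$. Rationality follows from Proposition \ref{basic}(2).

(2) By monotonicity, $\ttau(f^\alpha)$ is trivial at $x$ if and only if $\ini_i(N_\gamma)$ is trivial at $x$ for all $i\leq j$. This means that $N_\gamma\to R[\lambda]/(\lambda^{j+1})$ is surjective at $x$. We may assume $H=(x_n=0)$. By the restriction theorem for test ideals, the image of $N_\gamma$ in $\cO_H[\lambda]$ contains the corresponding module for $f|_H$. Nakayama's lemma gives the claim.
\end{proof}

\section{Comparison with higher multiplier ideals}
We now start with a complex function $f$ and the log resolution $\pi$ of \S2.4. We write $x_i$ and $f$ also for their pullbacks to $Y$. Let $\xi=(\xi_1,\dots,\xi_n)$ and $\sigma$ be variables.

\subsection{The Higgs complex}
For $0\leq\beta<1$ consider
\[
\cK_\beta=\Big(\Omega_Y^\bullet(\log E)(-G_\beta)[\xi,\sigma],\ \big(\sigma\,d\log f-\textstyle\sum_i\xi_i\,dx_i\big)\wedge\Big).
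\]
It is the direct sum of subcomplexes $\cK_{\beta,k}$, $k\geq0$, where the $q$-th term of $\cK_{\beta,k}$ has degree $k+q-n$ in $(\xi,\sigma)$. Over $U$ it is the Koszul complex of the elements $\sigma f_i/f-\xi_i$. Hence
\[
\HH^n(U,\cK_\beta)=R_f[\sigma]\,dx=R_f[\lambda]\,dx,\qquad\lambda=\sigma/f,
\]
with $\xi_i$ acting as $\lambda f_i$. The following is a form of the birational description of the $V$-filtration due to Chen and Musta\c t\u a \cite{CM}. We derive it from (V1) and (V2).

\begin{proposition}\label{higgs}
We have $\HH^i(Y,\cK_\beta)=0$ for $i\neq n$. Restriction to $U$ is injective on $\HH^n(Y,\cK_\beta)$, with image $\bigoplus_{k\geq0}\tJ(f^{k+\beta})\lambda^k\,dx$.
\end{proposition}
\begin{proof}
Let $\vartheta\in\Omega^1_Y\otimes T_Y$ be the tautological element, and consider
\begin{equation}\label{koszulY}
\Big(\Omega^\bullet_Y(\log E)(-G_\beta)\otimes(\mathrm{Sym}\,T_Y)[\sigma],\ (\sigma\,d\log f-\vartheta)\wedge\Big).
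\end{equation}
Near a point of $E$, choose \'etale local coordinates with $f=y_1^{m_1}\cdots y_r^{m_r}$, and let $\zeta_i$ be the symbol of $\partial/\partial y_i$. Then \eqref{koszulY} is the Koszul complex of the $n$ elements
\[
m_i\sigma-y_i\zeta_i\quad(i\leq r),\qquad-\zeta_i\quad(i>r)
\]
of $\cO_Y[\zeta,\sigma]$. Their zero locus has dimension $n+1$ over $U$. Over $E$ it satisfies $\sigma=0$ and $y_i\zeta_i=0$ for $i\leq r$, so it has dimension at most $n$ there. Thus the sequence is regular, and the quotient is Cohen--Macaulay and has no $f$-torsion.

It follows that \eqref{koszulY} has cohomology only in degree $n$, and that this cohomology embeds in its restriction $\omega_U[\lambda]$. The image is the submodule generated by $\omega_Y(-\lfloor\beta\Delta\rfloor)$ under the symbols of vector fields and of $s$. By (V1), it is $\omega_Y\otimes\gr^FV^{>\beta}B_g$. So \eqref{koszulY}, shifted by $n$, is a flat resolution of this module over $\mathrm{Sym}\,T_Y$. (Passing to right modules changes the sign of the action of $T_Y$, which is immaterial.)

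The associated graded of a filtered direct image is
\[
\gr^F\pi_+\mathcal M=R\pi_*\big(\gr^F\mathcal M\otimes^L_{\mathrm{Sym}\,T_Y}\pi^*\mathrm{Sym}\,T_X\big).
\]
Tensoring \eqref{koszulY} with $\pi^*\mathrm{Sym}\,T_X=\cO_Y[\xi]$ sends $\vartheta$ to $\sum_i\xi_idx_i$ and yields $\cK_\beta$. The proposition now follows from (V2), since the trace map is the identity over $U$.
\end{proof}

Let $m$ be a common multiple of the coefficients of $\Delta$. Then $G_\beta$, and hence $\tJ(f^\alpha)$, is constant on each interval $[i/m,(i+1)/m)$.

\subsection{Reduction modulo $p$}
Choose models over $A$ such that $X_A$ is smooth with geometrically integral fibers and \'etale coordinates $x_i$, the map $Y_A\to X_A$ is projective and an isomorphism over $U_A$, and $(Y_A,E_A)$ is a smooth pair with relative simple normal crossings and $\mathrm{div}(f)=\Delta_A$.

There are only finitely many complexes $\cK_\beta$, and their hypercohomology modules on $Y_A$ are finite over $R_A[\xi,\sigma]$. Put $M_\beta=\HH^n(Y_A,\cK_\beta)$. By Proposition \ref{higgs} and generic freeness, we may localize $A$ so that:
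\begin{itemize}
\item the hypercohomology vanishes in degrees other than $n$;
\item $M_\beta$ has no $f$-torsion, and $M_\beta$ and $M_\beta/fM_\beta$ are flat over $A$;
\item the image of $M_\beta$ in $R_A[1/f][\lambda]\,dx$ lies in $R_A[\lambda]\,dx$.
\end{itemize}
Writing $M_\beta=\bigoplus_k\tJ(f^{k+\beta})_A\lambda^kdx$ gives models of all the ideals $\tJ(f^\alpha)$ at once. We may assume that they decrease with $\alpha$. Indeed, this amounts to the finitely many inclusions $M_{\beta'}\subset M_\beta$ for $\beta'\geq\beta$ and $(M_0)_{\geq1}\subset\lambda M_\beta$ of finitely generated modules.

Let $\tJ(f^\alpha)_\kappa$ be the image of $\tJ(f^\alpha)_A$ in $R_\kappa$. By flatness, hypercohomology commutes with base change to $\kappa$, and $M_\beta\otimes\kappa$ has no $f$-torsion. Therefore \emph{Proposition \ref{higgs} holds on every closed fiber, with the ideals $\tJ(f^\alpha)_\kappa$.}

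\subsection{The twisted de Rham complex}
For $0\leq\gamma<1$ consider, over $A$ or over $\kappa$,
\[
\cC_\gamma=\Big(\Omega_Y^\bullet(\log E)(-G_\gamma)[\xi,s],\ d+\big(s\,d\log f-\textstyle\sum_i\xi_i\,dx_i\big)\wedge\Big).
\]
Identifying $\omega(-\xi)^b$ with $\omega\otimes\partial^b$, we may write its terms as $\Omega^q_Y(\log E)(-G_\gamma)\otimes_R\cD[s]$. The differential becomes
\[
\omega\otimes P\longmapsto(d\omega+s\,d\log f\wedge\omega)\otimes P+\textstyle\sum_i(dx_i\wedge\omega)\otimes\partial_iP,
\]
which is right $\cD[s]$-linear. We regard right modules as left modules through the anti-involution that fixes $R[s]$ and sends $\partial_i$ to $-\partial_i$. Over $U$, the relations in top degree express $\xi_i$ as $\partial_i+sf_i/f$. So there is an isomorphism of $\cD[s]$-modules
\begin{equation}\label{overU}
\HH^n(U,\cC_\gamma)\cong R_f[s]f^s,\qquad h\,\xi^b\,dx\longmapsto\partial^b(hf^s).
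\end{equation}
On a closed fiber, let $W_\gamma\subset R_\kappa[1/f][s]f^s$ be the image of $\HH^n(Y_\kappa,\cC_\gamma)$.

\begin{lemma}\label{sandwich}
$(1)$ We have $N_\gamma\subset W_\gamma$.

$(2)$ There is an integer $c_0\geq0$, independent of the closed fiber, with $W_0\subset\cD[s]f^{s-c_0}$.
\end{lemma}
\begin{proof}
(1) Let $q=p^e$. A form in $f^{\lceil q\gamma\rceil}R_\kappa\,dx$ pulls back to a section of $\omega_{Y_\kappa}(-q\lfloor\gamma\Delta\rfloor)$. The operator $\mathrm C^e$ maps this sheaf to $\omega_{Y_\kappa}(-\lfloor\gamma\Delta\rfloor)=\Omega^n_{Y_\kappa}(\log E)(-G_\gamma)$. So $\tau(f_\kappa^\gamma)\,dx$ consists of global sections of the top term of $\cC_\gamma$. Hence the $\cD[s]$-module $W_\gamma$ contains $\tau(f_\kappa^\gamma)f^s$.

(2) Let $F_k\cC_0^q$ consist of the elements of degree at most $k+q-n$ in $(\xi,s)$. This filtration is exhaustive, $F_{-1}=0$, and its associated graded complex is $\cK_0$. The latter has hypercohomology only in degree $n$. So $\HH^n(Y_A,\cC_0)$ and $\HH^n(Y_\kappa,\cC_0)$ are filtered $\cD[s]$-modules with associated graded modules $M_0$ and $M_0\otimes\kappa$.

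Lift a finite set of homogeneous generators of $M_0$ to $\HH^n(Y_A,\cC_0)$. The reductions of these lifts generate $\HH^n(Y_\kappa,\cC_0)$ over $\cD[s]$. It suffices to choose $c_0$ so that the images of the lifts under \eqref{overU} lie in $R_A[s]f^{s-c_0}$.
\end{proof}

\subsection{Comparison of the two complexes}
In this subsection we work on a closed fiber and drop the subscript $\kappa$ from $Y$, $R$ and $f$. The next proposition is the main step.

\begin{proposition}\label{key}
Let $k\geq0$ and $0\leq a<p$ be integers, let $0\leq\gamma<1$, and put $\beta=(a+\gamma)/p$. Then
\[
f^{pk}L_{a,k}(W_\gamma)=\big(\tJ(f^{k+\beta})_\kappa\big)^{[p]}.
\]
\end{proposition}
\begin{proof}
Put $z=s-a$ and $\cA=\Omega^\bullet_Y(\log E)(-G_{p\beta})$. Since $G_{p\beta}=G_\gamma+a\Delta$, multiplication by $f^a$ identifies $\cC_\gamma$ with
\[
\cC=(\cA[\xi,z],\delta),\qquad\delta=d+\big(z\,d\log f-\textstyle\sum_i\xi_i\,dx_i\big)\wedge .
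\]
The isomorphism \eqref{overU} becomes $\HH^n(U,\cC)=R_f[z]f^z$, $h\xi^bdx\mapsto\partial^b(hf^z)$. Put
\[
\eta_i=\xi_i^p,\qquad\fm=(\eta_1,\dots,\eta_n,z)\subset\mathbb F_p[\xi,z],\qquad\Lambda=\mathbb F_p[\xi,z]/\fm,
\]
and let $\fm^i$ be the unit ideal for $i\leq0$. Tensor products below are over $\mathbb F_p$.

\emph{Step 1: a filtration of $\cC$.} Let $P^\bullet$ be the d\'ecalage of the $\fm$-adic filtration, indexed by
\[
P^l\cC^q=\{u\in\fm^{l+q-n}\cC^q:\ \delta u\in\fm^{l+q-n+1}\cC^{q+1}\}.
\]
Then $P^0\cC=\cC$, $P^l\cC^n=\fm^l\cC^n$, and
\begin{equation}\label{cofinal}
\fm^l\cC\subset P^l\cC\subset\fm^{l-n}\cC .
\end{equation}
The natural map from $\gr_P^l\cC$ to the complex with terms $\mathcal H^q(\gr_\fm^{l+q-n}\cC)$, whose differential is the connecting homomorphism, is a quasi-isomorphism \cite[1.3.3--1.3.4]{De}.

To compute this complex we conjugate by an Artin--Hasse exponential, a device used for twisted de Rham complexes by Ogus and Vologodsky \cite[Theorem 4.28]{OV} and by Zhang \cite[\S3]{Zh}. The series $\mathrm{AH}(u)=\exp(\sum_{r\geq0}u^{p^r}/p^r)$ has $p$-integral coefficients, and $d\log\mathrm{AH}(u)=\sum_{r\geq0}u^{p^r-1}du$. Put $\varepsilon=\prod_i\mathrm{AH}(\xi_ix_i)$. It acts invertibly on the terms of each $\cC/\fm^l\cC$, and
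\[
\varepsilon^{-1}\delta\,\varepsilon=d+\Big(z\,d\log f+\sum_i\sum_{r\geq1}\xi_i^{p^r}x_i^{p^r-1}dx_i\Big)\wedge .
\]
The summands with $r\geq2$ lie in $\fm^2$. Hence $\varepsilon$ identifies $\gr_\fm\cC$ with $(\cA,d)\otimes\Lambda[\eta,z]$, and the connecting homomorphism with the wedge product by
\[
z\,d\log f+\textstyle\sum_i\eta_i\,x_i^{p-1}dx_i=z\,\mathrm C^{-1}(d\log f)+\sum_i\eta_i\,\mathrm C^{-1}(dx_i).
\]
For any real $t$ one has $\lceil(1+\lfloor pt\rfloor)/p\rceil=1+\lfloor t\rfloor$, so $\lceil G_{p\beta}/p\rceil=G_\beta$. We apply \eqref{cartier} and match the variables $\sigma,\xi_i$ of $\cK_\beta$ with $z,-\eta_i$. This gives a quasi-isomorphism
\[
\gr^l_P\cC\longrightarrow\cK_{\beta,l}\otimes\Lambda .
\]
By \S4.2, $\gr^l_P\cC$ has hypercohomology only in degree $n$, and
\begin{equation}\label{graded}
\HH^n(Y,\gr_P^l\cC)=I_l\,\sigma^ldx\otimes\Lambda,\qquad I_l:=f^{-l}\tJ(f^{l+\beta})_\kappa\subset R_f.
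\end{equation}

\emph{Step 2: lifting classes.} Put $H=\HH^n(Y,\cC)$ and $H_r=\HH^n(Y,\cC/P^r\cC)$. By Step 1, the maps $H_{r+1}\to H_r$ are surjective, and $H_r$ has a filtration whose graded pieces are the groups \eqref{graded} for $0\leq l<r$.

The complex $\cC$ is a bounded complex of coherent $\cO_Y^p[\xi,z]$-modules with linear differentials, and $Y$ is proper over $X$. By the theorem on formal functions and \eqref{cofinal}, $\varprojlim H_r$ is the $\fm$-adic completion $\widehat H$ of the finite $R^p[\xi,z]$-module $H$. Thus $\widehat H\to H_r$ is surjective. Since $\fm^r$ kills $H_r$ and $\widehat H/\fm^r\widehat H=H/\fm^rH$, the map $H\to H_r$ is surjective too.

\emph{Step 3: restriction to $U$.} The element $\eta_i$ acts on $R_f[z]f^z$ as $\partial_i^p$, which is zero modulo $z$. So the $\fm$-adic and $z$-adic filtrations of this module agree. As $U$ is affine and $P^r\cC^n=\fm^r\cC^n$, restriction gives a filtered map
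\[
H_r\longrightarrow R_f[z]f^z/z^rR_f[z]f^z.
\]
Let $\varphi_l:I_l\,\sigma^ldx\otimes\Lambda\to R_f$ be its $l$-th graded piece, where we identify $h\in R_f$ with $z^lhf^z$.

Write $v=(x_1\cdots x_n)^{p-1}$, so that $\mathrm C^{-1}(h\,dx)=h^pv\,dx$. Let $h\in I_l$ and $0\leq b_i<p$. Over $U$, the class $h\sigma^ldx\otimes\xi^b$ is represented by $\varepsilon z^l\xi^bh^pv\,dx$. Modulo $\fm$ we have $\varepsilon=\sum_{0\leq b_i'<p}\xi^{b'}x^{b'}/b'!$. Therefore
\[
\varphi_l(h\sigma^ldx\otimes\xi^b)=h^p\sum_{0\leq b'_i<p}\frac{\partial^{b+b'}(x^{b'}v)}{b'!}=h^p\,\partial^b(v).
\]
The last equality holds because $\partial_i^{t}(x_i^{t+p-1})=0$ for $0<t<p$. The elements $\partial^b(v)$ are nonzero constant multiples of the monomials $\prod_ix_i^{p-1-b_i}$, so they form a basis of $R$ over $R^p$. Consequently $\varphi_l$ is injective, and its image is $f^{-pl}(\tJ(f^{l+\beta})_\kappa)^{[p]}$.

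\emph{Step 4: conclusion.} By Step 2, the image of $W_\gamma$ modulo $z^{k+1}$ is the image of $H_{k+1}$. Since $\varphi_0,\dots,\varphi_{k-1}$ are injective, an element of $H_{k+1}$ maps to a multiple of $z^k$ exactly when it lies in the last step $\HH^n(Y,\gr_P^k\cC)$ of the filtration. Thus $L_{a,k}(W_\gamma)$ is the image of $\varphi_k$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We may assume $p>c_0$. Let $\alpha\geq0$, and write $p\alpha=pk+a+\gamma$ with $k,a,\gamma$ as in Proposition \ref{key}. Lemma \ref{twodefs}, Lemma \ref{sandwich}(1) and Proposition \ref{key} give
\[
\ttau(f_\kappa^\alpha)^{[p]}=f^{pk}L_{a,k}(N_\gamma)\subset f^{pk}L_{a,k}(W_\gamma)=\big(\tJ(f^\alpha)_\kappa\big)^{[p]}.
\]
This proves the second inclusion of the theorem.

For the first, let $j'=pk'+a'$ be the smallest integer with $j'\geq p\alpha+c_0$ and $c_0\leq a'<p$. Then $j'\leq p\alpha+c$, where $c:=2c_0+1$. The substitution $h(s)f^s\mapsto h(s+c_0)f^{s+c_0}$ is a $\cD$-linear bijection which carries $\cD[s]f^{s-c_0}$ onto $N_0$. Hence
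\[
L_{a',k'}(\cD[s]f^{s-c_0})=L_{a'-c_0,k'}(N_0).
\]
By Proposition \ref{key}, Lemma \ref{sandwich}(2) and Lemma \ref{twodefs},
\[
\big(\tJ(f^{j'/p})_\kappa\big)^{[p]}=f^{pk'}L_{a',k'}(W_0)\subset f^{pk'}L_{a'-c_0,k'}(N_0)=\ttau(f_\kappa^{(j'-c_0)/p})^{[p]}.
\]
Both families are decreasing, so
\[
\tJ(f^{\alpha+c/p})_\kappa\subset\tJ(f^{j'/p})_\kappa\subset\ttau(f_\kappa^{(j'-c_0)/p})\subset\ttau(f_\kappa^\alpha).
\]
Finally, for fixed $\alpha$ and large $p$, the numbers $\alpha$ and $\alpha+c/p$ lie in the same interval $[i/m,(i+1)/m)$. Then the two outer ideals of the theorem coincide. \qed

\section{Further consequences}
Whenever a point $x$ is given, we enlarge $A$ so that $x$ extends to a section, and we denote its reductions again by $x$.

\subsection{The minimal exponent}
\begin{proof}[Proof of Corollary \ref{minexp}]
Put $\alpha_0=\talpha_x(f)$, a positive multiple of $1/m$. By \eqref{saitomin}, the ideal $\tJ(f^{\alpha_0})$ vanishes at $x$ and $\tJ(f^{\alpha_0-1/m})$ does not. Both facts persist for a general reduction. By Theorem \ref{main}, $\ttau(f_\kappa^{\alpha_0})$ vanishes at $x$, while $\ttau(f_\kappa^\alpha)$ is trivial at $x$ whenever $\alpha+c/p<\alpha_0$.
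\end{proof}

\subsection{Roots of the Bernstein--Sato polynomial}
The congruence in the next proof extends the one found for the $\nu$-invariants in \cite{MTW}.

\begin{proof}[Proof of Theorem \ref{roots}]
Choose $P(s)\in\cD[s]$ with $P(s)f^{s+1}=b_f(s)f^s$. Setting $s=-1$ shows that $P(-1)$ kills $1$. So $P(s)=(s+1)Q(s)+\sum_iP_i\partial_i$, and dividing by $s+1$ gives
\[
\widetilde b_f(s)f^s=Q(s)f^{s+1}+\textstyle\sum_iP_i\,f_if^s.
\]
This identity specializes to a general reduction, where it says that $\widetilde b_f(s)f^s\in N'$. By Lemma \ref{shift}, $\lambda\widetilde b_f(s)N_0\subset\lambda N'\subset N_0$. If $w\in N_0$ has the form $g\lambda^j+(\text{higher terms})$, then by \eqref{operators}
\[
\lambda\widetilde b_f(s)w=\widetilde b_f(j)\,g\,\lambda^{j+1}+(\text{higher terms}).
\]
Thus $\ttau(f_\kappa^{j/p})=\ttau(f_\kappa^{(j+1)/p})$ unless $\widetilde b_f(j)=0$ in $\kappa$.

The roots of $\widetilde b_f$ are rational \cite{Ka}. Enlarge $m$ so that it clears their denominators. Suppose that the two ideals differ. Then $p$ divides $m(j+\rho)$ for some root $-\rho$. By Theorem \ref{main}, the family $\tJ(f^\bullet)$ has a jumping number $\alpha\in\frac1m\mathbb Z$ with $j<p\alpha\leq j+1+c$. The integer $m(p\alpha-j-\rho)$ is divisible by $p$, and it is bounded independently of $j$ and $\kappa$. So it is zero for large $p$.

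For $j=\widetilde\nu_x(f_\kappa)$ the two ideals differ at $x$, and $j/p<\tfpt_x(f_\kappa)\leq(j+1)/p$. By Corollary \ref{minexp}, the same argument applies with $\alpha=\talpha_x(f)$.
\end{proof}

\begin{example}\label{diagonal}
Let $f=x_1^{d_1}+\dots+x_n^{d_n}$ in characteristic $p$, where $d_i\geq2$ and $p\nmid d_i$. Let $r_i$ be the remainder of $p$ modulo $d_i$, and put $j_i=\lfloor(p-1)/d_i\rfloor=(p-r_i)/d_i$. We claim that
\[
\widetilde\nu_0(f)=\sum_ij_i=p\sum_i\frac1{d_i}-\sum_i\frac{r_i}{d_i}.
\]
By Euler's identity, $N_0=\cD\cdot1\subset R[\lambda]$. So $N_0$ is spanned over $R$ by the products $\prod_i\nabla_i^{b_i}(1)$. At the origin, $\nabla_i^{b}(1)$ vanishes unless $b<p$ and $d_i\mid b$, in which case it is a constant multiple of $\lambda^{b/d_i}$. This gives $\widetilde\nu_0(f)\leq\sum_ij_i$. In one variable, Proposition \ref{basic}(1) and Euler's identity provide an operator in $x_i$ and $\partial_i$ that sends $1$ to $\lambda^{j_i}+(\text{higher terms})$. The product of these operators gives the opposite inequality.

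For $d_1=\dots=d_n=2$ we get $\widetilde\nu_0(f)=n(p-1)/2$.
\end{example}

\begin{remark}
The $F$-pure threshold is conjectured to equal the log canonical threshold for infinitely many $p$. The analogous statement for $\tfpt$ is false. For the quadric above with $n\geq3$ we have $\widetilde\nu_0(f)\geq p$, so $\tau(f^\gamma)$ is trivial for all $\gamma<1$. Hence
\[
\tfpt_0(f)=\frac{\widetilde\nu_0(f)+1}p=\frac n2-\frac{n-2}{2p}
\]
for every odd $p$. This also shows that the order $1/p$ of the error in Theorem \ref{main} and Corollary \ref{minexp} cannot be improved.
\end{remark}

\subsection{The spectrum and higher rational singularities}
\begin{proof}[Proof of Corollary \ref{spectrum}]
(1) The microlocal $V$-filtration induces on the Milnor algebra the filtration whose jumps are the spectral numbers, see \cite{JKSY}. That is,
\[
\#\{i:\alpha_i\leq\alpha\}=\dim_{\mathbb C}\cO_{X,x}\big/\big(\tJ(f^\alpha)+\mathrm{Jac}(f)\big).
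\]
This length is preserved by a general reduction, and Theorem \ref{main} applies.

(2) A reduced hypersurface is $k$-rational if and only if $\talpha_x(f)>k+1$ at all its points, by Saito's appendix to \cite{FL} and by \cite{MP2}. By \eqref{saitomin}, this means that $\tJ(f^{k+1})$ is the unit ideal. An ideal is the unit ideal if and only if its general reduction is, so Theorem \ref{main} gives the claim.
\end{proof}

\end{document}
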